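\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hur}{H^1_{\mathrm{ur}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\h}{ht}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Nm}{N}
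\DeclareMathOperator*{\Avg}{Avg}

\title{The distribution of 2-Selmer ranks of hyperelliptic curves\\ with two marked points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A hyperelliptic curve of genus $g$ over $\Q$ with a marked Weierstrass point and a marked non-Weierstrass point has an equation $y^2=xf(x)$, with $f$ monic of degree $2g+1$. We order these curves by the height of $f$. On an explicit subfamily of density $\log(1+\frac1{2g})$, we prove that the 2-Selmer rank of the Jacobian has exactly the distribution predicted by Poonen and Rains. In particular, every possible 2-Selmer rank occurs for a positive proportion of the curves. A positive proportion have Mordell--Weil rank exactly one and, when $g\ge2$, exactly three rational points. In the whole family, we prove that the parity of the 2-Selmer rank is equidistributed, and that the proportion of Jacobians of rank at least $r$ is at most $r^{-(1-o(1))r}$. All of the results are unconditional.
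\end{abstract}

\section{Introduction}

The model of Poonen and Rains \cite{PR} predicts that the 2-Selmer rank of a random Jacobian, after the systematic classes have been discounted, equals $r$ with probability
\[
\alpha(r)=\prod_{j\ge0}\frac1{1+2^{-j}}\ \prod_{j=1}^{r}\frac{2}{2^j-1}.
\]
For families of curves over $\Q$ that vary in moduli, the main evidence comes from low moments. Bhargava and Shankar \cite{BS} computed the average size of the 2-Selmer group of an elliptic curve, and together with Swaminathan \cite{BSS} they bounded the second moment. For hyperelliptic curves, the average size was bounded by $3$ in the presence of a rational Weierstrass point by Bhargava and Gross \cite{BG}. It was bounded by $6$ in the presence of a rational non-Weierstrass point by Arul Shankar and Wang \cite{SW}, and by $6$ in the presence of both by Ananth Shankar \cite{Sh}. See \cite{Laga,Oller} for related families. A bound for the average does not by itself show that any particular rank occurs with positive probability.

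Entire distributions are known in families of quadratic twists, by work of Heath-Brown \cite{HB}, Swinnerton-Dyer \cite{SD}, Kane \cite{Kane}, Klagsbrun, Mazur and Rubin \cite{KMR}, and Smith \cite{Smith}. More generally, when the 2-torsion module is constant in the family, Koymans and Smith \cite{KS}, extending \cite{KPS}, determine the order of magnitude of all moments.

In this paper we determine the entire distribution on a positive proportion of the curves with two marked points. These curves vary in moduli, their 2-torsion fields vary, and they do not come in quadratic twist families, because twisting destroys the rationality of the non-Weierstrass point. Recall that the 2-Selmer group of an abelian variety $J$ over $\Q$ consists of the classes in $H^1(\Q,J[2])$ which come from $J(\Q_v)$ at every place $v$. It sits in an exact sequence
\[
0\to J(\Q)/2J(\Q)\to\Sel_2(J)\to\mathrm{Sha}(J)[2]\to0,
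\]
and its dimension over $\F_2$ is called the 2-Selmer rank.

Fix $g\ge1$ and put $n=2g+1$. Take a hyperelliptic curve of genus $g$ with a rational Weierstrass point $P_0$ and a rational non-Weierstrass point $\infty$, whose conjugate we call $\infty'$. Placing $P_0$ above $x=0$ and $\infty$ above $x=\infty$ gives an equation
\[
C_f:\ y^2=xf(x),\qquad f(x)=x^n+a_1x^{n-1}+\dots+a_n\in\Z[x],\qquad a_n\Disc(f)\ne0 .
\]
Let $\B$ be the set of such $f$, and let $J_f$ be the Jacobian of $C_f$. We order $\B$ by the height $\h(f)=\max_i|a_i|^{1/i}$, and all densities are taken in $\B$ with respect to this ordering. Let
\[
\B^\sharp=\{f\in\B:\ f(0)\text{ has a prime factor larger than }|f(0)|^{1-1/n}\}.
\]
This set has density $\log(1+\frac1{2g})$. Our main result is the following.

\begin{Theorem}\label{main}
For every $g\ge1$ and $r\ge0$, the set of $f\in\B^\sharp$ with $\dim\Sel_2(J_f)=r+1$ has density
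\[
\log\Big(1+\frac1{2g}\Big)\,\alpha(r).
\]
\end{Theorem}

The shift by one is due to the point $(\infty)-(P_0)\in J_f(\Q)$. Note that $\sum_r2^{r+1}\alpha(r)=6$, which is the constant in Shankar's theorem. Taking $r=0$ determines the Mordell--Weil rank.

\begin{Corollary}\label{rankone}
For every $g\ge1$, the set of $f\in\B$ such that $J_f(\Q)$ has rank exactly one and $\mathrm{Sha}(J_f)[2^\infty]=0$ has lower density at least $\alpha(0)\log(1+\frac1{2g})$, where $\alpha(0)=0.2097\ldots$.
\end{Corollary}

The published version of \cite{Sh} shows that most curves in Shankar's ordering have three rational points, in analogy with the large genus theorem of Poonen and Stoll \cite{PS}. Knowing the rank exactly gives a result which starts in genus two.

\begin{Theorem}\label{points}
For every $g\ge2$, a positive proportion of $f\in\B$ have the property that $J_f(\Q)$ has rank one and $C_f(\Q)=\{P_0,\infty,\infty'\}$.
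\end{Theorem}

The method also gives two results about the whole family.

\begin{Theorem}\label{whole}
Fix $g\ge1$.
\begin{enumerate}
\item[(a)] The set of $f\in\B$ with $\dim\Sel_2(J_f)$ even has density $1/2$.
\item[(b)] As $r\to\infty$, the upper density of the set of $f\in\B$ with $\dim\Sel_2(J_f)\ge r$ is at most $r^{-(1-o(1))r}$. The same bound therefore holds for the Mordell--Weil rank.
\end{enumerate}
\end{Theorem}

A bound for the $k$-th moment would give only $O(2^{-kr})$ in (b). Bounds of the shape $r^{-cr}$ were obtained in \cite{KS} for certain families with a constant torsion module.

The results have two limitations. First, we expect the distribution of Theorem \ref{main} to hold on all of $\B$, but we do not prove this. Second, our height is not the one in \cite{Sh}. We put the non-Weierstrass point at infinity, as in \cite{SW}, whereas Shankar puts the Weierstrass point there. The curves are the same, but densities for one ordering do not imply densities for the other.

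It makes no difference whether we count equations or marked curves. Each marked curve comes from exactly two $f\in\B$ for which no prime $p$ has $p^i\mid a_i$ for all $i$, and these are exchanged by $f(x)\mapsto-f(-x)$. Our proofs allow congruence conditions, and the $f$ that fail this minimality condition at some prime $p>w$ have upper density $O(1/w)$.

We start from an observation in \cite{Sh}. The Jacobians of $y^2=f(x)$ and $y^2=xf(x)$ have the same 2-torsion, while their local conditions can differ at primes dividing $f(0)$. The same is true of all the curves $y^2=(x-t)f(x)$, and these belong to our family, since they correspond to the translates $f(x+t)$. The polynomials of height less than $X$ thus fall into translation classes with roughly $X$ members each. Within a class the Galois module is fixed, and the local conditions are governed by the primes dividing $f(t)$.

In \S2 we show that each of these primes changes the Selmer rank by $\pm1$. We also show that the marked point forces the last prime to change it by $+1$, so that this prime need not be controlled at all. In \S3 we prove a Chebotarev theorem for almost all $f$, and we bound the initial rank using \cite{BG}. In \S4 we deduce that the primes of intermediate size drive the Markov chain of \cite{SD,KMR} to equilibrium. In \S5 we show that the primality of the last factor is independent of everything that came before. We prove Theorems \ref{main} and \ref{whole} and Corollary \ref{rankone} in \S6, and Theorem \ref{points} in \S7.

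Disposing of one uncontrolled prime by reciprocity is an old idea. It is combined with Schinzel's hypothesis to control Selmer groups in pencils in \cite{CSS}. The idea of replacing that hypothesis by an average over polynomials appears in the work of Skorobogatov and Sofos \cite{SS}.

\paragraph{Notation.} We write $\B(X)=\{f\in\B:\h(f)<X\}$ and $N=n(n+1)/2$, so that $\#\B(X)\sim2^nX^N$. We put $f_t(x)=f(x+t)$. The number of roots of $f$ modulo $m$ is $\rho_f(m)$, and the number of prime factors of $m$ is $\omega(m)$. Implied constants depend only on $g$ unless otherwise indicated. From now on, $o(1)$ refers to $X\to\infty$ with the parameters $r,w,W,\varepsilon$ held fixed.

\section{Descent and translation}

\subsection{Descent over an arbitrary field}
Let $k$ be a field of characteristic zero, and let $f\in k[x]$ be monic of degree $n$ with $a_n\Disc(f)\neq0$. Let $L=k[x]/(f)$, let $\gamma\in L$ be the image of $x$, and let $\Delta$ be the kernel of the norm $\Res_{L/k}\mu_2\to\mu_2$. Since $n$ is odd,
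\[
H^1(k,\Delta)=(L^\times/L^{\times2})_{\Nm=1}.
\]
The substitution $Z=a_n/x$, $Y=a_n^gy/x^{g+1}$ transforms $C_f$ into $Y^2=F(Z)$, where $F(Z)=Z^nf(a_n/Z)/a_n$. The polynomial $F$ is monic of degree $n$, with root $\Gamma=a_n/\gamma$. By the usual descent for odd degree curves \cite{Schaefer,Stoll}, we have $J_f[2]\cong\Delta$, and the Kummer map sends $(P)-(P_0)$ to $Z(P)-\Gamma$. In particular it sends $(\infty)-(P_0)$ to
\[
\delta=-a_n\gamma ,
\]
and it sends $(P)-(\infty)$ to $x(P)(x(P)-\gamma)$.

Let $\Lambda_k(f)\subset H^1(k,\Delta)$ be the image of $J_f(k)$. Every point of $J_f(k)$ is represented by a rational divisor avoiding any given finite set. Hence $\Lambda_k(f)$ is generated by the classes
\begin{equation}\label{gens}
\Nm_{L\otimes k'/L}\big(\xi(\xi-\gamma)\big),\qquad [k':k]<\infty,\quad \xi\in k',\quad \xi f(\xi)\in k'^{\times2}.
\end{equation}
We always identify $k[x]/(f_t)$ with $L$ by $x\mapsto\gamma-t$. In this way all the groups $\Lambda_k(f_t)$ with $f(t)\ne0$ lie in the same group $H^1(k,\Delta)$.

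For $c\in L^\times$, consider the quadratic form $Q_c(u)=\Tr_{L/k}(cu^2/f'(\gamma))$ on $L$. The form $Q_1$ is split, since it vanishes on the span of $1,\gamma,\dots,\gamma^{g-1}$. Multiplication embeds $\Delta$ in $\SO(Q_1)$. Its preimage in the spin group is a central extension of $\Delta$ by $\mu_2$, which gives a connecting map
\[
\mathbf q:H^1(k,\Delta)\to H^2(k,\mu_2).
\]
The geometric points of $\Delta$ are the sign changes on even sets of roots. The lifts of two such sets $S,T$ have commutator $(-1)^{\#(S\cap T)}$, which is their Weil pairing. So $\mathbf q$ is a quadratic form whose bilinear form is the cup product $\langle\ ,\ \rangle$; see \cite[\S2]{PR2}. Translating $f$ changes neither $\mathbf q$ nor $\langle\ ,\ \rangle$.

\begin{Proposition}\label{isotropic}
The form $\mathbf q$ vanishes on $\Lambda_k(f_t)$ for every $t\in k$ with $f(t)\ne0$.
\end{Proposition}
\begin{proof}
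We may take $t=0$, and we argue as in \cite[\S5]{Sh}. Bhargava and Gross \cite[\S5]{BG} prove that $\Tr(cu^2/F'(\Gamma))$ is split for every $c$ in the Kummer image of the Jacobian of $Y^2=F(Z)$. Now $F'(\Gamma)=-\Gamma^{n-2}f'(\gamma)$, which equals $\delta f'(\gamma)$ modulo squares. Thus $Q_{c\delta}$ is split for all $c\in\Lambda_k(f)$. Since $\delta\in\Lambda_k(f)$, the form $Q_c$ is split as well. So $c$ becomes trivial in $H^1(k,\SO(Q_1))$, and $\mathbf q$ factors through this set.
\end{proof}

\subsection{Local fields}
We write $\Lambda_v$ for $\Lambda_{\Q_v}$. Over $\Q_v$ we regard $\mathbf q$ and $\langle\ ,\ \rangle$ as $\F_2$-valued, and $\langle\ ,\ \rangle$ is the sum of the Hilbert symbols of the factors of $L\otimes\Q_v$. By Tate duality, $\Lambda_v(f)$ is its own annihilator. In particular its dimension is half that of $H^1(\Q_v,\Delta)$. Let $\Hur\subset H^1(\Q_p,\Delta)$ denote the unramified subgroup.

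\begin{Lemma}\label{unram}
Let $f\in\B$, and let $p$ be an odd prime with $p^2\nmid\Disc(f)$. The Kummer image at $p$ of the Jacobian of $y^2=f(x)$ is $\Hur$. If $p\nmid f(0)$, then also $\Lambda_p(f)=\Hur$.
\end{Lemma}
\begin{proof}
In both cases the discriminant of the curve has valuation at most one. The Weierstrass model is then regular with geometrically integral special fibre, so the N\'eron model has trivial component group. The conclusion is standard; see \cite[\S4]{Stoll}.
\end{proof}

Suppose now that $p>n$ and $p\nmid\Disc(f)$. The primes $\p$ of $L$ of degree one above $p$ are the ideals $(p,\gamma-t)$, where $t$ is a root of $f$ modulo $p$. The group $\Hur$ consists of the classes of units. Let $U_\p\subset\Hur$ be the subgroup of classes which are squares in $L_\p$.

\begin{Lemma}\label{node}
The subgroup $U_\p$ has index two in $\Hur$. If $\p=(p,\gamma-t)$ and $p\,\|\,f(t)$, then the class $\delta_t=f(t)(t-\gamma)$ is not in $\Hur$, and
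\[
\Lambda_p(f_t)=U_\p\oplus\langle\delta_t\rangle .
\]
This group depends only on $\p$. We denote it by $\Lambda_\p$.
\end{Lemma}
\begin{proof}
Write $L\otimes\Q_p=L_\p\times L'$, where $L_\p=\Q_p$ and $L'$ is unramified of degree $2g$. The $\p$-component of a class in $H^1(\Q_p,\Delta)$ is the norm of its $L'$-component. A unit in an unramified extension of $\Q_p$ is a square exactly when its norm is. This proves the first claim.

For the second claim we may take $t=0$. The element $\delta$ has valuation $2$ at $\p$, and valuation $1$ in each factor of $L'$. Hence for $c\in\Hur$, the pairing $\langle c,\delta\rangle$ counts modulo $2$ the factors of $L'$ in which $c$ is not a square. It therefore vanishes exactly when $c\in U_\p$. As $\Lambda_p(f)$ is isotropic and contains $\delta$, we get $\Lambda_p(f)\cap\Hur\subset U_\p$.

Next consider a generator \eqref{gens}, and the valuations of $\xi(\xi-\gamma)$ in the factors of $L'\otimes k'$. If $v(\xi)<0$, they are all even. If $v(\xi)>0$, they all equal $v(\xi)$. If $v(\xi)=0$, at most one of them is nonzero, and it equals $v(f(\xi))$, which is even. In each case the $L'$-component of the generator is, modulo squares, a unit times an element of $\Q_p^\times$. Thus $\Lambda_p(f)\subset\Hur\oplus\langle\delta\rangle$. Since $\dim\Lambda_p(f)=\dim\Hur$, the formula follows.

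Finally, let $t'$ be another choice of $t$. The $L'$-component of $\delta_t/\delta_{t'}$ is a square times an element of $\Z_p^\times$. Its norm is a square because $L'$ has even degree, so $\delta_t/\delta_{t'}\in U_\p$.
\end{proof}

\begin{Lemma}\label{constant}
Let $v$ be any place, and let $h\in\Q_v[x]$ be monic of degree $n$ with $h(0)\Disc(h)\ne0$. Then $\Lambda_v(f_t)=\Lambda_v(f)$ for all $(f,t)$ in some neighbourhood of $(h,0)$. In particular, $\Lambda_\infty(f_t)$ is constant on every interval of $t$ containing no root of $f$.
\end{Lemma}
\begin{proof}
Choose pairs $(k_i,\xi_i)$ whose classes \eqref{gens} form a basis of $\Lambda_v(h)$. For $(f,t)$ near $(h,0)$, the elements $\xi_if(\xi_i)$ and $(\xi_i-t)/\xi_i$ are nonzero squares in $k_i$. So the classes $\Nm(\xi_i(\xi_i-\gamma))$ formed with $f$ lie in both $\Lambda_v(f)$ and $\Lambda_v(f_t)$. By the implicit function theorem, there is an isomorphism $\Q_v[x]/(f)\cong\Q_v[x]/(h)$ sending $x$ to an element close to $x$. These classes are therefore independent, and by dimension they span both groups.
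\end{proof}

\subsection{Changing one local condition}
Let $f\in\B$. By a \emph{Selmer structure} we mean a choice, at each place $v$, of a subgroup of the form $\Lambda_v(f_{t})$, where $t\in\Z$ may depend on $v$. We require the subgroup to be $\Hur$ for almost all $v$. The associated Selmer group consists of the classes of $H^1(\Q,\Delta)$ lying in the chosen subgroup at every place. The following is the analogue for translations of the basic step in \cite{KMR}.

\begin{Proposition}\label{step}
Let $\p$ be a degree one prime above a prime $p>n$ with $p\nmid\Disc(f)$. Let $S$ be the Selmer group of a structure whose condition at $p$ is $\Hur$, and let $S'$ be obtained by replacing this condition with $\Lambda_\p$. If every element of $S$ is a square in $L_\p$, then $S$ has index two in $S'$. Otherwise $S'$ has index two in $S$.
\end{Proposition}
\begin{proof}
Let $S_-\subset S_+$ be the groups obtained by imposing $U_\p$ and $U_\p^\perp$ at $p$. The space $U_\p^\perp/U_\p$ is two-dimensional with a nondegenerate pairing. Two of its three lines are $\Hur/U_\p$ and $\Lambda_\p/U_\p$. By Proposition \ref{isotropic}, the form $\mathbf q$ vanishes on $\Hur$ and on $\Lambda_\p$, so it takes the value $1$ on the remaining coset.

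By Poitou--Tate duality \cite[Theorem 2.3.4]{MR}, the image of $S_+$ in $U_\p^\perp/U_\p$ is its own annihilator, and so it is a line. For $c\in S_+$, the Brauer class $\mathbf q(c)$ vanishes at all places other than $p$, and hence also at $p$. The line is therefore $\Lambda_\p/U_\p$ or $\Hur/U_\p$. In the first case $S=S_-$ and $S'=S_+$. In the second case $S=S_+$ and $S'=S_-$.
\end{proof}

Fix a number $w>2n$. For each translation class $\{f_t:t\in\Z\}$ and each prime $p>w$, choose a member of the class whose constant term is prime to $p$, and let $\Lambda_p^0$ be its Kummer image at $p$. By Lemma \ref{unram}, we have $\Lambda^0_p=\Hur$ whenever $p^2\nmid\Disc(f)$.

\begin{Definition}
Let $f\in\B$. A positive squarefree divisor $m$ of $f(0)$ is admissible if its prime factors exceed $w$ and do not divide $\Disc(f)$. For such $m$, let $s(f,m)$ be the dimension of the Selmer group with the following conditions:
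\[
\Lambda_v(f)\ \text{ if $v=\infty$ or $v\le w$},\qquad \Lambda_{(p,\gamma)}\ \text{ if $p\mid m$},\qquad \Lambda_p^0\ \text{ otherwise}.
\]
We call $f$ regular if $p^2\nmid f(0)\Disc(f)$ for all primes $p>w$.
\end{Definition}

\begin{Proposition}\label{lastprime}
Let $f$ be regular, and let $M$ be the product of the primes $p>w$ dividing $f(0)$.
\begin{enumerate}
\item[(a)] If $m\mid M$, then $\dim\Sel_2(J_f)-s(f,m)$ is a sum of $\omega(M/m)$ terms equal to $\pm1$.
\item[(b)] If $q$ is a prime dividing $M$, then $\dim\Sel_2(J_f)=s(f,M/q)+1$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Lemmas \ref{unram} and \ref{node}, the Selmer group defining $s(f,M)$ is $\Sel_2(J_f)$. So (a) follows from Proposition \ref{step}. For (b), apply that proposition at $q$ with $S'=\Sel_2(J_f)$. The class $\delta$ lies in $S'$, since it comes from a rational point. It is ramified at $q$, so it does not lie in $S$. Hence $S$ has index two in $S'$.
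\end{proof}

We deal with the small primes by a congruence condition. Let $W=\prod_{p\le w}p^K$. Call a residue class $\cS$ of monic polynomials modulo $W$ \emph{stable} if, for all $f\in\cS$ and all $p\le w$,
\[
p^K\nmid f(0)\Disc(f),\qquad\text{and}\qquad\Lambda_p(f_t)=\Lambda_p(f)\ \text{ for all }t\in W\Z .
\]
By Lemma \ref{constant}, the proportion of stable classes tends to $1$ as $K\to\infty$. We always choose $K$ so large that this proportion is at least $1-1/w$. On a stable class the integer $b=\gcd(f(0),W)$ is constant, and $f(0)/b$ is prime to $W$. For $f$ in a stable class and $m$ admissible, the definitions give
\begin{equation}\label{invariance}
s(f_t,m)=s(f,m)\qquad\text{if $mW\mid t$ and $f$ has no real root between $0$ and $t$.}
\end{equation}

\section{Typical polynomials}
In this section we collect the properties of almost all $f$ that we shall need. Put $\ell=\log\log X$, and call a prime $p$ a \emph{middle prime} if
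\[
\exp(\ell^2)<p\le X^{1/\ell^2}.
\]
The sum of $1/p$ over the middle primes is $\ell+O(\log\ell)$. Over the other primes up to $X^n$ it is $O(\log\ell)$.

\subsection{Regularity}
\begin{Lemma}\label{regular}
The set of $f\in\B$ which are not regular has upper density $O(1/w)$.
\end{Lemma}
\begin{proof}
The polynomial $a_n\Disc(f)$ in the variables $a_i$ is squarefree, so it vanishes on a proportion $O(p^{-2})$ of the classes modulo $p^2$. Hence the primes $w<p\le X^{1/2}$ account for $O(X^N/w)$ elements of $\B(X)$.

It remains to treat $p>X^{1/2}$. Bhargava, Shankar and Wang \cite[Theorem 1.5]{BSW} prove that the number of $f\in\B(X)$ with $p^2\mid\Disc(f)$ for some such $p$ is $O_\varepsilon(X^{N-1/5+\varepsilon})$. Clearly only $o(X^N)$ polynomials have $p^2\mid a_n$ for some such $p$. Finally, if $p$ divides both $a_n$ and $\Disc(f)$, then it divides $\Disc(f-a_n)$, which does not depend on $a_n$. This integer vanishes for $o(X^N)$ polynomials. Otherwise it has $O(1)$ prime factors above $X^{1/2}$, and these divide a proportion $O(X^{-1/2})$ of the possible $a_n$.
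\end{proof}

\subsection{A Chebotarev theorem for almost all fields}
Let $L$ be a field of degree $n$ whose Galois closure has group $S_n$. For $c\in L^\times$, let $\chi_c$ be the character of $L(\sqrt c)/L$. We call $L$ \emph{exceptional} if there is a nontrivial $c\in(L^\times/L^{\times2})_{\Nm=1}$ such that the product $D$ of the primes ramified in $L(\sqrt c)/\Q$ is at most $X^{n^2}$, and
\[
\Big|\sum_{\substack{p\text{ middle}\\p\nmid D}}\ \sum_{\Nm\p=p}\frac{\chi_c(\p)}p\Big|>\frac1\ell .
\]
Stronger results of the following kind are proved in \cite{LTZ}. We give a direct proof by Linnik's device of raising to a high power in the large sieve; compare \cite{DK}.

\begin{Proposition}\label{cheb}
Up to isomorphism, there are at most $X^{o(1)}$ exceptional fields.
\end{Proposition}
\begin{proof}
For each exceptional $L$ choose one such $c$, and write $D_L$ for its $D$. Let $V_L$ be the Artin representation of $\Q$ induced from $\chi_c$. Its image is a group of signed permutation matrices which is contained in $\Delta\rtimes S_n$ and surjects onto $S_n$. The only quadratic extension of $L$ in its Galois closure is $L(\sqrt{\Disc L})$, and $\Disc L$ does not have square norm. So the image meets $\Delta$ nontrivially. As $n$ is odd, $\Delta$ is a simple $S_n$-module, and so the image is all of $\Delta\rtimes S_n$. It follows that $V_L$ is irreducible. Moreover $V_L$ determines $L$, because $\Delta$ is the largest normal $2$-subgroup of the image and $S_n$ has a single conjugacy class of subgroups of index $n$.

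Let $a_L$ be the completely multiplicative function with $a_L(p)=\sum_{\Nm\p=p}\chi_c(\p)$ if $p\nmid D_L$ and $p>(2n)^4$, and with $a_L(p)=0$ otherwise. Suppose that $L\not\cong L'$. Then $V_L\otimes V_{L'}$ is a sum of representations induced from characters of the factors of $L\otimes L'$. None of these characters is trivial, since $V_L$ and $V_{L'}$ are distinct, irreducible and self-dual. Hence $L(s,V_L\otimes V_{L'})$ is a product of entire Hecke $L$-functions of conductor $X^{O(1)}$. The series $\sum_m a_L(m)a_{L'}(m)m^{-s}$ is this function times an Euler product which converges absolutely, and is at most $X^{O(1)}$, for $\Re s\ge3/4$. By the convexity bound, the series is holomorphic and $O(X^C|s|^C)$ in that region, for some $C=C(n)$.

Put $A=4C+4$ and $u(m)=e^{-m/X^{A+2}}-e^{-m/X^A}$. Then $u\ge0$, and $u\ge1/2$ on $[X^A,X^{A+1}]$. The Mellin transform of $u$ is $\Gamma(s)(X^{(A+2)s}-X^{As})$, which is holomorphic for $\Re s>-1$. We obtain
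\begin{equation}\label{orth}
\sum_m\frac{a_L(m)a_{L'}(m)u(m)}m\ll
\begin{cases}X^{-1}&\text{if }L\not\cong L',\\(\log X)^{n^2}&\text{if }L=L'.\end{cases}
\end{equation}
The first bound follows by moving the contour to $\Re s=-1/4$. The second follows from $|a_L(p)|\le n$ and $u(m)\ll m^{-1/\log X}$.

Split the middle primes into at most $(\log X)/\ell$ sets $\mathcal P$, each contained in an interval $(y,2y]$ with $\exp(\ell^2)\le y\le X^{1/\ell^2}$. Every exceptional $L$ satisfies $|\sum_{p\in\mathcal P}a_L(p)/p|\ge1/\log X$ for some $\mathcal P$. Fix $\mathcal P$, and let $E$ be the number of fields satisfying this inequality. Let $k$ be the least integer with $y^k\ge X^A$, so that $k\ll(\log X)/\ell^2$. Then
\[
\Big(\sum_{p\in\mathcal P}\frac{a_L(p)}p\Big)^k=\sum_{X^A\le m\le X^{A+1}}\frac{\beta(m)a_L(m)}m,\qquad0\le\beta(m)\le k!,\qquad\sum_m\frac{\beta(m)}m\le1 .
\]
Sum this over the $E$ fields with suitable signs, and apply Cauchy--Schwarz in $m$ followed by \eqref{orth}. The result is
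\[
E^2(\log X)^{-2k}\ll k!\,\big(E(\log X)^{n^2}+E^2X^{-1}\big).
\]
Since $k!(\log X)^{2k}=X^{O(1/\ell)}$, this gives $E\le X^{o(1)}$.
\end{proof}

\subsection{Translation classes}
Let $\cO(X)$ be the set of translation classes meeting $\B(X)$. We represent each class by its unique member with $0\le a_1<n$. This member has height $O(X)$, since its roots are $O(X)$. Thus $\#\cO(X)\ll X^{N-1}$. Each class has $O(X)$ members in $\B(X)$, and at least $X$ members in $\B(C_0X)$ for a suitable constant $C_0$. So to bound the sum over $\cO(X)$ of a nonnegative translation invariant function, we may sum it over $\B(C_0X)$ and divide by $X$.

\begin{Definition}
A class in $\cO(X)$, and each of its members $f$, is called typical if:
\begin{enumerate}
\item[(i)] $f$ has Galois group $S_n$, and $\Q[x]/(f)$ is not exceptional;
\item[(ii)] the sum $T_f$ of $\rho_f(p)/p$ over the middle primes $p\nmid\Disc(f)$ is at least $\ell/2$;
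\item[(iii)] the Jacobian of $y^2=f(x)$ has 2-Selmer rank at most $\sqrt\ell$, and at most $\sqrt\ell$ primes satisfy $p^2\mid\Disc(f)$.
\end{enumerate}
\end{Definition}

\begin{Proposition}\label{typical}
All but $o(X^{N-1})$ classes in $\cO(X)$ are typical. Moreover,
\[
\sum_{f\in\cO(X)}Z_f^2\ll X^{N-1}(\log X)^2,\qquad\text{where}\quad Z_f=\sum_{m\le X}\frac{\mu^2(m)\rho_f(m)}m .
\]
\end{Proposition}
\begin{proof}
Almost all $f$ have Galois group $S_n$, by Hilbert's irreducibility theorem. A field of degree $n$ contains $O(X^n)$ integers whose conjugates are all $O(X)$, uniformly in the field, because distinct integers differ by at least $1$ in some embedding. So by Proposition \ref{cheb}, the exceptional fields account for at most $X^{n+o(1)}=o(X^N)$ polynomials. This deals with (i).

As $a_n$ varies, the functions $\rho_f(p)-1$ are bounded and have mean zero. For two distinct middle primes, the mean of their product over $\B(C_0X)$ is $O(X^{-1})$, by the Chinese remainder theorem. Hence the sum of $(\rho_f(p)-1)/p$ over the middle primes has bounded mean square. The $O(\log X)$ middle primes dividing $\Disc(f)$ contribute $o(1)$. This deals with (ii).

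For (iii), we use the theorem of Bhargava and Gross \cite[Theorem 1.1]{BG}. It implies that the sum of $\#\Sel_2$ over the Jacobians of the curves $y^2=F(x)$ is $O(Y^{N-1})$, where $F$ runs over the separable monic integer polynomials of degree $n$, trace zero and height less than $Y$. (They count minimal equations. The others are obtained by multiplying the roots by $d^2$, and $\sum_d(Y/d^2)^{N-1}\ll Y^{N-1}$.) The curve $y^2=f(x)$ is isomorphic to $y^2=F(x)$ for $F(x)=n^{2n}f((x-na_1)/n^2)$, and the map $f\mapsto F$ is at most $n$-to-one on our representatives. This gives the first half of (iii). The second half follows from Lemma \ref{regular} on letting $w\to\infty$.

Finally, let $m,m'\le X$ be squarefree. The function $\rho_f(m)\rho_f(m')$ is periodic in $a_{n-1}$ and $a_n$ with period at most $X^2$, and both coefficients range over intervals at least this long. Its mean over a full period is $\prod_{p\mid(m,m')}(2-1/p)$. So the mean of $Z_f^2$ over $\B(C_0X)$ is
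\[
\ll\sum_{m,m'\le X}\frac{2^{\omega((m,m'))}}{mm'}\ll(\log X)^2.\qedhere
\]
\end{proof}

\section{The Markov chain}
Let $f\in\B(X)$ be typical. Let $\mathfrak P_f$ be the set of degree one primes of $L$ lying above middle primes that do not divide $\Disc(f)$. Then $T_f=\sum_{\p\in\mathfrak P_f}1/\Nm\p$, and $\ell/2\le T_f\le n\ell$. Let $\mathfrak M_f$ be the set of products of at most $2n\ell$ elements of $\mathfrak P_f$ with distinct norms. Every $\m\in\mathfrak M_f$ satisfies $\Nm\m\le X^{2n/\ell}$.

Let $m_0$ be an admissible divisor of $f(0)$ with no middle prime factor, and let $\m\in\mathfrak M_f$. Start with the Selmer structure defining $s(f,m_0)$, and for each $\p\mid\m$ replace the condition at $\Nm\p$ by $\Lambda_\p$. We write $s(f,m_0;\m)$ for the dimension of the resulting Selmer group.

\begin{Proposition}\label{markov}
Fix $w$ and $r$. Uniformly for typical $f\in\B(X)$, and for $m_0$ as above with $m_0\le X$ and $\omega(m_0)\le\sqrt\ell$, we have
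\[
\sum_{\substack{\m\in\mathfrak M_f\\s(f,m_0;\m)=r}}\frac1{\Nm\m}=(\alpha(r)+o(1))\sum_{\m\in\mathfrak M_f}\frac1{\Nm\m}.
\]
\end{Proposition}
\begin{proof}
By Lemma \ref{unram} and condition (iii), the local conditions defining $s(f,1)$ differ from those of the Jacobian of $y^2=f(x)$ at no more than $w+\sqrt\ell$ places. The local cohomology groups have bounded dimension. Together with Proposition \ref{step}, this shows that $r_0=s(f,m_0)$ is $O_w(\sqrt\ell)$.

Choose $\p_1,\p_2,\ldots\in\mathfrak P_f$ independently, taking $\p$ with probability $1/(T_f\Nm\p)$. Independently choose $k$ from the Poisson distribution with mean $T_f$. A given $\m\in\mathfrak M_f$ equals $\p_1\cdots\p_k$ with probability $e^{-T_f}/\Nm\m$. The probability that $k>2n\ell$, or that two of $\p_1,\dots,\p_k$ have the same norm, is $o(1)$. It therefore suffices to show that $s(f,m_0;\p_1\cdots\p_k)=r$ with probability $\alpha(r)+o(1)$.

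Suppose that $j\le2n\ell$, and that $\p_1,\dots,\p_j$ have been chosen with distinct norms. Let $S$ be the current Selmer group, and let $d$ be its dimension. For $c\in S$, the field $L(\sqrt c)$ is unramified at all primes $p>w$ not dividing $\Disc(f)\,m_0\Nm(\p_1\cdots\p_j)$. So the product of its ramified primes is at most $X^{n(n-1)+1+o(1)}\le X^{n^2}$. The field $L$ is not exceptional, and the removal of $O(\log X)$ middle primes changes our sums by $O(e^{-\ell^2}\log X)$. Hence for nontrivial $c\in S$,
\[
\frac1{T_f}\sum_\p\frac{\chi_c(\p)}{\Nm\p}=O(\ell^{-2}),
\]
where $\p$ runs over the primes of $\mathfrak P_f$ whose norms have not yet been used. For $c=1$ the left side is $1+O(\ell^{-2})$. The indicator function of the event that all of $S$ consists of squares at $\p$ is $2^{-d}\sum_{c\in S}\chi_c(\p)$. By Proposition \ref{step}, the next prime therefore changes the dimension according to the rule
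\begin{equation}\label{chain}
d\mapsto d+1\ \text{ with probability }2^{-d},\qquad d\mapsto d-1\ \text{ with probability }1-2^{-d},
\end{equation}
up to an error $O(\ell^{-2})$ which is uniform in $d$. Over $O(\ell)$ steps, the sequence of dimensions can thus be coupled with the Markov chain \eqref{chain} so that the two agree with probability $1-O(1/\ell)$.

Running \eqref{chain} for $k$ steps is the same as running it in continuous time, at rate one, for time $T_f\ge\ell/2$. This continuous time chain is irreducible. Its stationary distribution is $\alpha$, because
\[
\alpha(d)\,2^{-d}=\alpha(d+1)\,(1-2^{-d-1}).
\]
From any state $d\ge2$ the mean step is at most $-1/2$, so the expected time to reach the state $1$ is at most $2r_0+1$. With probability $1-o(1)$, the chain thus visits $1$ before time $\ell/4$. It then runs for a further time of at least $\ell/4$, and the chain started at $1$ converges to $\alpha$.
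\end{proof}

\section{Prime values along translation classes}
Fix $w$, $W$ and a stable class $\cS$ modulo $W$, with $b$ as in \S2.3. Put $\kappa=W/\varphi(W)$. For $k\in\Z$, let $\vartheta(k)=\log|k|$ if $|k|$ is prime and $\vartheta(k)=0$ otherwise. We extend $\mu$ to an even function on $\Z$ with $\mu(0)=0$.

We use the Siegel--Walfisz theorem in short intervals, in the following form. It is known with any exponent larger than $3/5$ in place of $0.65$; see \cite{PPS} for the primes and \cite{Ram} for the M\"obius function.

\begin{Lemma}\label{short}
Fix $A>0$. Let $P$ be the set of integers congruent to $a$ modulo $d$ in a subinterval of $[-x,x]$ of length at least $x^{0.65}$. If $d\le(\log x)^A$, then the mean of $\vartheta$ on $P$ is
\[
\frac d{\varphi(d)}\one_{(a,d)=1}+O_A\big((\log x)^{-A}\big).
\]
If $d$ is fixed, then the mean of $\mu$ on $P$ tends to zero as $x\to\infty$, uniformly in $P$.
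\end{Lemma}

For $m$ prime to $W$, let $\cS_m=\{f\in\cS:m\mid f(0)\}$ and $\cS_m(X)=\cS_m\cap\B(X)$. In view of \eqref{invariance}, we call a function $\psi:\cS_m\to[-1,1]$ \emph{periodic} if $\psi(f_t)=\psi(f)$ whenever $mW\mid t$ and $f$ has no real root between $0$ and $t$.

\begin{Proposition}\label{primes}
Fix $0<\varepsilon<1$. The following estimates are uniform in $m\le X^{1-\varepsilon}$ prime to $W$, and in the periodic function $\psi$ on $\cS_m$.
\begin{enumerate}
\item[(a)] $\displaystyle\Avg_{f\in\cS_m(X)}\psi(f)\Big(\vartheta\Big(\frac{f(0)}{bm}\Big)-\kappa\Big)=O(\kappa w^{-1/2})+o(1)$.
\item[(b)] If $m=1$, then $\displaystyle\Avg_{f\in\cS_1(X)}\psi(f)\,\mu\Big(\frac{f(0)}b\Big)=o(1)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
For (a), put $\lambda=\vartheta-\kappa$ and $J=\lfloor(\log X)^3\rfloor$. Let $t_j=jbmW$ for $1\le j\le J$. Translation by $t_j$ permutes $\cS_m$, and translation by any real $t$ with $|t|\le t_J$ changes $a_i$ by $O(X^{i-2\varepsilon/3})$. So for all but a proportion $O_W(X^{-\varepsilon/2})$ of the $f\in\cS_m(X)$, all of these translates have height less than $X$ and nonzero constant term. Since $\lambda=O(\log X)$, the average in (a) is
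\[
\Avg_f\ \psi(f)\,\frac1J\sum_{j\le J}\lambda\Big(\frac{f(t_j)}{bm}\Big)+o(1).
\]
Apply Cauchy--Schwarz to remove $\psi$, expand the square, and translate once more. The square of the displayed average is then at most
\begin{equation}\label{vdc}
\frac{R(0)}J+\frac2J\sum_{1\le j\le J}|R(j)|+o(1),\qquad R(j)=\Avg_f\ \lambda\Big(\frac{f(0)}{bm}\Big)\lambda\Big(\frac{f(jbmW)}{bm}\Big).
\end{equation}
The first term is $o(1)$.

To evaluate $R(j)$ for $j\ge1$, note that $\cS_m(X)$ is a product of arithmetic progressions, one for each coefficient. The integer $k=a_n/(bm)$ runs over a residue class modulo $W/b$, subject to $|k|<X^n/(bm)$. It is prime to $W$, and $W/b$ has the same prime factors as $W$. We have
\[
\frac{f(t_j)}{bm}=k+jWa_{n-1}+\sum_{i=2}^na_{n-i}(jW)^i(bm)^{i-1},\qquad a_0=1.
\]
Fix all the coefficients except $a_{n-1}$. This expression then runs over a progression with difference $jW^2$, whose terms are congruent to $k$ modulo $jW$. The terms are $O(X^n)$, and they fill an interval of length at least $X^{n-1}$. As $(n-1)/n\ge2/3$, Lemma \ref{short} applies. It shows that the mean of $\lambda$ on this progression is
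\[
\kappa\big(\sigma(j)\one_{(k,j)=1}-1\big)+O\big((\log X)^{-2}\big),\qquad\sigma(j)=\prod_{p\mid j,\ p>w}\frac p{p-1}.
\]
Now multiply by $\lambda(k)$ and average over $k$. The means of $\vartheta(k)$ and of $\vartheta(k)\one_{(k,j)=1}$ are both $\kappa+o(1)$, and the mean of $\one_{(k,j)=1}$ is $1/\sigma(j)+o(1)$. Hence $R(j)=\kappa^2(\sigma(j)-1)+o(\sigma(j))$. Finally,
\[
\frac1J\sum_{j\le J}(\sigma(j)-1)\le\sum_{d>w}\frac1{d\varphi(d)}\ll\frac1w .
\]
Substituting into \eqref{vdc} proves (a).

For (b), repeat the argument with $\lambda=\mu$ and with $J$ fixed. Lemma \ref{short} gives $R(j)=o(1)$ for $j\ge1$. So the average is at most $J^{-1/2}+o(1)$ in absolute value, and $J$ is arbitrary.
\end{proof}

\section{Selmer groups}
We first record how Proposition \ref{markov} is applied inside a translation class. Let $h\in\cO(X)$. The set of real $t$ with $\h(h_t)<X$ and $h(t)\ne0$ is a union of $O(1)$ intervals $I$, each of length $O(X)$. Fix the following data:
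\begin{equation}\label{data}
\text{an interval $I$;}\qquad\text{a class $\tau$ mod $W$ with $h_\tau$ in a stable class;}\qquad\text{a root $\tau_0$ of $h$ mod $m_0$.}
\end{equation}
Here $m_0$ is squarefree, prime to $W\Disc(h)$, and free of middle primes. If some integer $t\in I$ is congruent to $\tau$ and to $\tau_0$, choose one and let $h^*$ be the corresponding translate of $h$. If there is none, the data contribute nothing to the sums below.

Consider pairs $(m_1,\tau_1)$, where $m_1$ is a product of at most $2n\ell$ distinct middle primes not dividing $\Disc(h)$, and $\tau_1$ is a root of $h$ modulo $m_1$. For typical $h$, these correspond bijectively to the ideals $\m=(m_1,\gamma-\tau_1)$ in $\mathfrak M_{h^*}$, where $\gamma$ is the root of $h$. By stability and Lemma \ref{constant}, every integer $t\in I$ congruent to $\tau$, $\tau_0$ and $\tau_1$ satisfies
\begin{equation}\label{transfer}
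s(h_t,m_0m_1)=s(h^*,m_0;\m).
\end{equation}

We shall also use the fact that, for all but $o(X^N)$ of the $f\in\B(X)$,
\begin{equation}\label{anatomy}
\text{$f(0)$ has at most $2n\ell$ middle prime factors, and at most $\sqrt\ell$ other prime factors.}
\end{equation}
The first bound is the Hardy--Ramanujan theorem. The second holds because the mean number of other prime factors is $O(\log\ell)$.

\subsection{The distribution of the 2-Selmer rank}
Theorem \ref{main} is the case $Q=1$ of the following.

\begin{Theorem}\label{strong}
Let $\cC\subset\B$ be the set of polynomials in a given residue class modulo $Q$. For every $r\ge0$, the set of $f\in\cC\cap\B^\sharp$ with $\dim\Sel_2(J_f)=r+1$ has density $Q^{-n}\log(1+\frac1{2g})\,\alpha(r)$.
\end{Theorem}
\begin{proof}
The number of positive $a\le x$ in a given class modulo $Q$ with a prime factor $q>x^{1-1/n}$ is
\[
\sum_{x^{1-1/n}<q\le x}\Big(\frac x{qQ}+O(1)\Big)=\frac xQ\log\frac n{n-1}+o(x).
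\]
Replacing $x^{1-1/n}$ by $a^{1-1/n}$ changes this count by $o(x)$. So $\cC\cap\B^\sharp$ has density $Q^{-n}\log(1+\frac1{2g})$, and we must show that
\[
E=\sum_{f\in\cC\cap\B^\sharp\cap\B(X)}\big(\one_{\dim\Sel_2(J_f)=r+1}-\alpha(r)\big)
\]
is $o(X^N)$. Fix a small $\varepsilon>0$ and a large $w>\max(Q,2n)$, and take $W$ divisible by $Q$.

\paragraph{Step 1: removing the largest prime.}
Let $\cM$ be the set of squarefree integers $m=m_0m_1$ prime to $W$ with the following properties: $m_1$ is a product of at most $2n\ell$ middle primes, and $m_0\le X^{1-\varepsilon}$ is a product of at most $\sqrt\ell$ other primes. For large $X$, every $m\in\cM$ is at most $X^{1-\varepsilon/2}$. For a stable class $\cS$ and $f\in\cS_m$, put
\[
\psi_m(f)=\begin{cases}\one_{s(f,m)=r}-\alpha(r)&\text{if }(m,\Disc(f))=1,\\0&\text{otherwise.}\end{cases}
\]
This function is periodic, by \eqref{invariance}. We claim that
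\begin{equation}\label{step1}
E=\sum_{\substack{\cS\subset\cC\\\text{stable}}}\ \sum_{m\in\cM}\frac1{\log(X^n/m_0)}\sum_{f\in\cS_m(X)}\psi_m(f)\,\vartheta\Big(\frac{f(0)}{bm}\Big)+O\big((\varepsilon+w^{-1}+o(1))X^N\big).
\end{equation}
The $f$ with $|f(0)|<X^n/\ell$ contribute $o(X^N)$ to both sides, by Chebyshev's bound for $\vartheta$. Consider any other $f$ for which $|f(0)|=bmq$, with $m\in\cM$ and $q$ prime. Then $bm<|f(0)|^{1/n}$, so $f\in\B^\sharp$ and $m$ is unique. Also $\log q=(1+o(1))\log(X^n/m_0)$. If $f$ is regular, then Proposition \ref{lastprime}(b) shows that $\psi_m(f)$ is the term of $f$ in $E$.

Conversely, consider an $f$ occurring in $E$ which is regular, lies in a stable class, satisfies \eqref{anatomy}, and has $|f(0)|\ge X^n/\ell$. Then $|f(0)|=bmq$ with $bm<X$, and $m\in\cM$ unless $bm>X^{1-\varepsilon}$. The number of integers $dq<X^n$ with $X^{1-\varepsilon}<d<X$ and $q$ prime is $O(\varepsilon X^n)$. Irregular polynomials and unstable classes contribute $O((w^{-1}+o(1))X^N)$, by Lemma \ref{regular} and the choice of $W$. This proves \eqref{step1}.

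\paragraph{Step 2: removing the primality condition.}
We have $\#\cS_m(X)=(1+o(1))\#\cS_1(X)/m$. The sum of $1/m$ over $m\le X$ prime to $W$ is $(1+o(1))\kappa^{-1}\log X$. So by Proposition \ref{primes}(a), replacing $\vartheta$ by the constant $\kappa$ in \eqref{step1} changes the contribution of $\cS$ by $O((w^{-1/2}+o(1))\#\cS_1(X))$. Summed over $\cS$, the change is $O((w^{-1/2}+o(1))X^N)$.

\paragraph{Step 3: summing over translation classes.}
It remains to bound, for each stable $\cS$, the sum
\[
E_\cS=\sum_{m\in\cM}\frac1{\log(X^n/m_0)}\sum_{f\in\cS_m(X)}\psi_m(f).
\]
Write $f=h_t$ with $h\in\cO(X)$, and split the sum according to $h$, $m_0$, the data \eqref{data}, and the pair $(m_1,\tau_1)$. The number of $t$ in each piece is $|I|/(Wm_0m_1)+O(1)$. The error terms add up to
\[
O_W\Big(X^{N-1}\sum_{m\le X^{1-\varepsilon/2}}n^{\omega(m)}\Big)=o(X^N).
\]
For any $h$, the main terms add up to $O(XZ_h/\log X)$ by the trivial bound. If $h$ is typical, we first sum over $(m_1,\tau_1)$. By \eqref{transfer} and Proposition \ref{markov}, this improves the trivial bound by a factor $o(1)$. Therefore
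\[
E_\cS\ll\frac X{\log X}\Big(o(1)\sum_{h\in\cO(X)}Z_h+\sum_{h\text{ not typical}}Z_h\Big)+o(X^N).
\]
By Proposition \ref{typical} and Cauchy--Schwarz, this is $o(X^N)$.

We conclude that $\limsup|E|/X^N\ll\varepsilon+w^{-1/2}$. Letting $\varepsilon\to0$ and $w\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rankone}]
Outside a set of density zero, $f\in\B^\sharp$ is irreducible, and by Lemma \ref{regular} the largest prime factor of $f(0)$ exceeds $n$ and does not divide $\Disc(f)$. Then $J_f(\Q)[2]=0$, and $\delta$ is nontrivial by Lemma \ref{node}. So $(\infty)-(P_0)$ is not divisible by $2$, and therefore has infinite order. If also $\dim\Sel_2(J_f)=1$, then the rank is one and $\mathrm{Sha}(J_f)[2]=0$. Now apply Theorem \ref{strong} with $r=0$.
\end{proof}

The same proof shows that a positive proportion of every residue class $\cC$ has rank one.

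\subsection{The whole family}
\begin{proof}[Proof of Theorem \ref{whole}(a)]
For regular $f$ in a stable class, Proposition \ref{lastprime}(a) gives
\[
(-1)^{\dim\Sel_2(J_f)}=(-1)^{s(f,1)}\mu(f(0)/b).
\]
The function $(-1)^{s(f,1)}$ is periodic. By Proposition \ref{primes}(b) and Lemma \ref{regular}, the mean of the left side over $\B(X)$ is $O(1/w)+o(1)$. Now let $w\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{whole}(b)]
Fix a large $r$, and put $y=X^{1/r^2}$ and $r_1=\lceil r^{2/3}\rceil$. At the cost of a set of upper density $O(1/w)$, we may assume that $f$ is regular and typical, lies in a stable class, and satisfies \eqref{anatomy}. Let $m=m(f)$ be the product of the primes in $(w,y]$ dividing $f(0)$. If $\dim\Sel_2(J_f)\ge r$, then by Proposition \ref{lastprime}(a) one of the following three cases holds.

\paragraph{Case 1: $f(0)$ has at least $r-r_1$ prime factors above $y$.}
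The proportion of such $f$ is at most
\[
\frac{1+o(1)}{(r-r_1)!}\Big(\sum_{y<p\le X^n}\frac1p\Big)^{r-r_1}=\frac{(\log(nr^2))^{r-r_1}}{(r-r_1)!}+o(1).
\]
The main term is $\exp(-r\log r+O(r\log\log r))$.

\paragraph{Case 2: $m>X^{1/2}$.}
The mean of $m^{1/\log y}$ is $\ll\prod_{p\le y}\big(1+(p^{1/\log y}-1)/p\big)\ll1$. So the proportion of such $f$ is $O(e^{-r^2/2})$.

\paragraph{Case 3: $m\le X^{1/2}$ and $s(f,m)\ge r_1$.}
Write $f=h_t$ and $m=m_0m_1$, where $m_1$ is the product of the middle primes dividing $m$. Fix $h$, $m_0$, the data \eqref{data}, and $(m_1,\tau_1)$. Then $t$ lies in a progression modulo $Wm$, and it avoids $\rho_h(p)\le n$ classes modulo each prime $p\in(w,y]$ not dividing $m$. By the upper bound sieve \cite[Theorem 2.2]{HR}, the number of such $t$ is $O(X\nu(m)/W)$, where
\[
\nu(m)=\prod_{w<p\le y}\Big(1-\frac{\rho_h(p)}p\Big)\prod_{p\mid m}\frac1{p-\rho_h(p)}.
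\]
The sum of $\rho_h(m)\nu(m)$ over all squarefree $m$ composed of primes in $(w,y]$ is exactly $1$. Moreover $\nu(m_0m_1)=(1+o(1))\nu(m_0)/m_1$. We sum first over $(m_1,\tau_1)$, using \eqref{transfer} and Proposition \ref{markov} for each of the ranks below $r_1$. We then sum over $m_0$, $\tau_0$, $\tau$, $I$ and $h$. This shows that the proportion of such $f$ is
\[
\ll\sum_{d\ge r_1}\alpha(d)+o(1)\ll2^{-r_1(r_1-1)/2}+o(1).
\]

None of these three bounds depends on $w$, so we may let $w\to\infty$. For large $r$ the first bound dominates, and the theorem follows.
\end{proof}

\section{Rational points}
Let $g\ge2$. By the remark after the proof of Corollary \ref{rankone}, Theorem \ref{points} is a consequence of the following proposition, which we prove by Chabauty's method.

\begin{Proposition}
Let $p\ge7$ be prime, and let $h\in\Z[x]$ be monic of degree $n$ and irreducible modulo $p$. Suppose that $f\in\B$ satisfies
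\[
f(x)\equiv p^nh\Big(\frac{x-1}p\Big)\pmod{p^{n+1}},
\]
and that $J_f(\Q)$ has rank one. Then $C_f(\Q)=\{P_0,\infty,\infty'\}$.
\end{Proposition}
\begin{proof}
After changing $h$ by a multiple of $p$, we may assume that the congruence is an equality. Write $h=\sum_ih_ix^{n-i}$, and put $G(T)=\sum_ih_i(T-p)^i$. Modulo $p$, the polynomial $G$ is separable of degree $n$ with constant term $1$. In the coordinates $s=x/(x-1)$ and $Y=y/(x-1)^{g+1}$, the curve becomes
\[
Y^2=s\,G(ps).
\]
If $x\in1+p\Z_p$, then $xf(x)$ has odd valuation $n$. Hence every point of $C_f(\Q_p)$ has $s\in\Z_p$. Let $R\in\Z_p[[T]]$ be the square root of $G$ with $R(0)\equiv1$ modulo $p$. Then $C_f(\Q_p)$ consists of the points
\[
(s,Y)=(z^2,\ zR(pz^2)),\qquad z\in\Z_p .
\]
The point $P_0$ has $z=0$, and the points $\infty$ and $\infty'$ have $z=\pm1$.

Since $g\ge2$, the differentials $s^i\,ds/2Y=z^{2i}\,dz/R(pz^2)$ are regular for $i=0,1$. Over $\Q_p(\sqrt p)$, the curve has the smooth model $(\sqrt p\,Y)^2=TG(T)$ with $T=ps$. In this model all of $C_f(\Q_p)$ lies in the residue disc of $P_0$, on which $\sqrt p\,z$ is a parameter. The abelian integrals from $P_0$ are therefore given by termwise integration. Writing $1/R=\sum_jc_jT^j$, they are
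\[
I_i(z)=z^{2i+1}A_i(z^2),\qquad A_i(s)=\sum_{j\ge0}\frac{c_jp^js^j}{2i+2j+1}.
\]
As $p\ge7$, the coefficients of $A_0$ and $A_1$ lie in $\Z_p$ and tend to zero, and $A_0\equiv1$ and $A_1\equiv1/3$ modulo $p$. So $\Phi(s)=sA_1(s)/A_0(s)$ is an integral convergent power series congruent to $s/3$ modulo $p$. In particular it is injective on $\Z_p$.

The pair $(I_0,I_1)$ is the restriction to the curve of a homomorphism $J_f(\Q_p)\to\Q_p^2$, and it is nonzero at $z=1$. Since $J_f(\Q)$ has rank one, its value at any rational point is a multiple of its value at $z=1$. For a rational point with $z\ne0$, we have $I_0(z)\neq0$, and so $\Phi(z^2)=\Phi(1)$. Hence $z=\pm1$.
\end{proof}

\end{document}
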